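\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\AP}{\mathcal{AP}}
\newcommand{\SL}{SL(2,\mathbb{R})}
\newcommand{\Cov}{\mathsf{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Invariant measures of the absolute period foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every ergodic invariant probability measure for the absolute period foliation of an affine invariant manifold is of one of three Lebesgue types. On a component of a stratum, the Lebesgue measure is the only invariant probability measure for which almost every differential has dense periods and a dense $\SL$-orbit. This uniqueness holds for every complex Rel subfoliation as well.
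\end{abstract}

\maketitle

\section{Introduction}

An abelian differential on a closed surface of genus $g\geq 2$ has a cohomology class relative to its zeros, and these classes are local coordinates on its stratum. Let $p$ be the projection from real relative cohomology to absolute cohomology. Once the zeros are numbered, the monodromy acts trivially on $\ker p$. Every subspace $0\neq V\subset\ker p$ therefore defines a \emph{complex Rel foliation} $\AP_V$, whose leaves are parallel to $V\otimes\C$. For $V=\ker p$ this is the \emph{absolute period foliation}. The same definitions apply to an affine invariant manifold, with $\ker p$ replaced by its intersection with the tangent space. All differentials in this paper have area one.

The leaves carry a natural volume. A measure is \emph{invariant} if locally it is the product of this volume with a transverse measure. It is \emph{ergodic} if every saturated Borel set is null or conull.

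Ergodicity of the Lebesgue measure on the principal stratum is due to McMullen \cite{McM14} for $g=2,3$, and to Calsamiglia, Deroin and Francaviglia \cite{CDF23} and Hamenst\"adt \cite{H15} in general. Winsor \cite{Wi21} extended it to connected strata, where he also found the leaf closures outside of a subvariety \cite{Wi26}. Ygouf \cite{Y21} treated affine invariant manifolds of rank one. Chaika and Weiss \cite{CW24} showed that real Rel flows are mixing on all strata, relying on an announced measure classification for products of strata. The connectivity theorems in \cite{CDF23,Wi21} allow one to study other invariant measures by homogeneous dynamics. They apply to the full foliation of the principal stratum, and to typical periods in connected strata.

We strengthen ergodicity to a uniqueness statement, for all strata and all $V$.

\begin{theo}\label{unique}
Let $\mathcal Q$ be a component of a stratum of genus $g\geq2$ with at least two numbered zeros, and let $0\neq V\subset\ker p$. The normalized Lebesgue measure is the only $\AP_V$-invariant probability measure on $\mathcal Q$ for which almost every differential has a dense group of absolute periods and a dense $\SL$-orbit. In particular, it is ergodic.
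\end{theo}

For the absolute period foliation itself we need no hypothesis on the measure or on the ambient manifold. If $\cC$ is an affine invariant manifold, let $\cC_\Z\subset\cC$ be the set of differentials for which the imaginary parts of the absolute periods form the group $\Z$. This set is real affine in period coordinates, and its Lebesgue measure is invariant.

\begin{theo}\label{classify}
Let $\mu$ be an ergodic invariant probability measure for the absolute period foliation of an affine invariant manifold, with leaves of positive dimension. Then one of the following holds.
\begin{enumerate}
\item $\mu$ is the affine measure of an affine invariant submanifold.
\item $\mu$ is the normalized volume of a closed leaf.
\item There is an affine invariant submanifold $\cC$ of rank at least two, defined over $\Q$, such that up to the action of $\SL$, $\mu$ is the normalized restriction of the Lebesgue measure of $\cC_\Z$ to a saturated set.
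\end{enumerate}
\end{theo}

Up to $\SL$ there are only countably many measures of the third type. If $\cC$ is a connected stratum, then the saturated set is conull in $\cC_\Z$ by Theorem 1.4 of \cite{Wi21}. For general $\cC$ we do not prove that it is a whole component of $\cC_\Z$.

Call $V$ \emph{isotrivial} if the Hodge structure on the projected tangent bundle $p(T\cC)$ is constant along the leaves of $\AP_V$. Both theorems are derived from the following.

\begin{theo}\label{general}
Let $\cC$ have rank at least two and let $V$ be non-isotrivial. Let $\mu$ be an ergodic $\AP_V$-invariant probability measure for which almost every $\SL$-orbit is dense in $\cC$. If $\mu$ is not the affine measure, then $\cC$ is defined over $\Q$ and, up to the action of $\SL$, the measure $\mu$ is carried by $\cC_\Z$, is invariant under the horocycle flow, and has absolutely continuous conditional measures on strong unstable leaves.
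\end{theo}

This resembles the theorem of Benoist and Quint \cite{BQ11}, but the proof does not use their exponential drift. In Section \ref{sec2} we deduce from \cite{EMM15,EFW18} that the holonomy of $\mu$ preserves no measure on a projective bundle. In Section \ref{sec3} we observe a random point of a transversal through Gaussian noise. After averaging over scales, the information in the observation is a geodesically convex function of the covariance of the noise. This forces the transverse measure to be flat at most scales. In Section \ref{sec4} we magnify the flat pieces with holonomy maps and obtain invariance under a horocycle flow. Section \ref{sec5} completes the proofs. Averaging over scales and magnifying by the dynamics are ideas from fractal geometry, see Hochman and Shmerkin \cite{HS15}.

\section{The holonomy of the absolute period foliation}\label{sec2}

Let $\cC$ be an affine invariant manifold with affine probability measure $\lambda$. We replace $\cC$ by a connected finite cover of its normalization which is a manifold and on which the zeros are numbered. Let $\T$ be the flat real subbundle of relative cohomology such that the cone over $\cC$ is modeled on $\T\otimes\C=\T\otimes\R^2$. Let $\Gamma$ be the monodromy group, let $R=\T\cap\ker p$, and fix $0\neq V\subset R$. We write $\langle\,,\rangle$ for the intersection form and for its pullback by $p$.

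For $\omega\in\cC$ let $P\subset p\T$ be the plane spanned by the real and imaginary parts of $\omega$, and put
\[H=P^\perp\subset p\T,\qquad E=\{v\in\T\mid pv\in H\}/V.\]
These bundles are flat along the leaves of $\AP_V$ and along $\SL$-orbits. We use the following known results.

\begin{itemize}
\item[(F1)] Orbit closures are affine invariant manifolds, and there are countably many of these. If the orbit of $\omega$ is dense in $\cC$, then the averages of the Dirac masses at $g_tr_\theta\omega$ over $0\leq t\leq t_0$ and $0\leq\theta\leq2\pi$ converge to $\lambda$ as $t_0\to\infty$ \cite{EMM15}. Here $g_t$ is the diagonal group and $r_\theta$ the rotation group. This passes to our cover because $\lambda$ is $g_t$-ergodic there.
\item[(F2)] The field of definition of $\cC$ is a totally real number field. Its embeddings $\sigma\neq{\rm id}$ give real variations of Hodge structure $p\T^\sigma$, the \emph{conjugates} of $p\T$ \cite{Wr14,F16}. On $p\T$ and on each conjugate, $\Gamma$ is Zariski dense in the symplectic group \cite[Corollary 1.7]{F17}.
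\item[(F3)] The algebraic hulls of the $\SL$-action on $H$, $p\T^\sigma$ and $E$ are $Sp(H)$, $Sp(p\T^\sigma)$ and $Sp(H)\ltimes{\rm Hom}(H,R/V)$ \cite[Theorem 1.2]{EFW18}.
\item[(F4)] If ${\rm sys}$ is the length of a shortest saddle connection, then $\lambda\{{\rm sys}\leq\epsilon\}=O(\epsilon^2)$ by the Siegel--Veech formula \cite{EM01}.
\end{itemize}

Transversally, $\AP_V$ is modeled on
\[\mathcal X=\{x=(a,b)\in(\T/V)\otimes\R^2\mid\langle a,b\rangle=1\}.\]
The tangent space of $\mathcal X$ at $x$ is the sum of $E_x\otimes\R^2$ and the tangent space of the $\SL$-orbit. The horocycle flow is $u_t(a,b)=(a+tb,b)$. On the level set of $b$ through a point $x_0=(a_0,b)$ we have coordinates $a=a_0+y+tb$ with $y\in E_{x_0}$ and $t\in\R$. In these coordinates the distribution $E\otimes(1,0)$ is spanned by the vector fields
\begin{equation}\label{heis}
\nabla_v=\partial_v-\langle y,v\rangle\partial_t\quad(v\in E_{x_0}),\qquad [\nabla_v,\nabla_w]=-2\langle v,w\rangle\partial_t.
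\end{equation}

\begin{lemma}\label{liouville}
Let $\mathbb V$ be $H$ or a conjugate of $p\T$. Suppose that, $\lambda$-almost everywhere, $\mathbb V$ has a measurable compatible complex structure which is flat along the leaves. Then the Hodge structure of $\mathbb V$ is constant along all leaves.
\end{lemma}

\begin{proof}
Realize the Siegel space of $\mathbb V$ as a bounded domain centered at the flat complex structure. On a plaque, the Hodge structure is then a bounded holomorphic matrix function $\Psi$, well defined up to a constant unitary change of basis. With derivatives taken along the leaves, we have $\Delta|\Psi|^2=2|\nabla\Psi|^2$. Integration by parts and the Cauchy--Schwarz inequality give
\[\int\chi^2|\nabla\Psi|^2d\lambda=O\Bigl(\int|\nabla\chi|^2d\lambda\Bigr)\]
for compactly supported Lipschitz functions $\chi$.

Let $\chi$ be $0$ for ${\rm sys}\leq\epsilon^2$, $1$ for ${\rm sys}\geq\epsilon$, and affine in $\log{\rm sys}$ in between. The function ${\rm sys}$ is uniformly Lipschitz along the leaves, so by (F4) the right hand side is $O(1/|\log\epsilon|)$. Hence the leafwise derivative of the Hodge structure vanishes almost everywhere, and everywhere by continuity.
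\end{proof}

From now until the end of Section \ref{sec4}, we assume that $\cC,V,\mu$ are as in Theorem \ref{general}.

\begin{proposition}\label{noflat}
Let $\mathbb W$ be the dual bundle $E^*$, or a bundle associated to $H$ or to a conjugate of $p\T$ by a nontrivial irreducible representation of the symplectic group. There is no measurable family of probability measures on the fibres of $\mathbb P(\mathbb W)$, defined $\mu$-almost everywhere, which is flat along the leaves.
\end{proposition}

\begin{proof}
We first prove this for almost every ergodic component of $\lambda$ in place of $\mu$. Let $\mathbb V$ be $H$, $E$ or $p\T^\sigma$. Let $G_\omega\subset GL(\mathbb V_\omega)$ be the algebraic hull of the holonomy over the component of $\omega$, that is, the group preserving all measurable leafwise flat subbundles of tensor bundles. This group also preserves every leafwise flat family of probability measures on an associated projective bundle \cite[Sections 3.2, 9.2]{Z84}. The group $\SL$ preserves $\lambda$, the foliation and the connection, so ${\rm Lie}(G_\omega)$ is an $\SL$-invariant subbundle of ${\rm End}(\mathbb V)$. It is therefore an ideal in the Lie algebra of the group listed in (F3).

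It suffices to show that this ideal is everything. Indeed, the groups in (F3) are generated by unipotent one-parameter subgroups. By Poincar\'e recurrence an invariant probability measure on $\mathbb P(\mathbb W)$ is carried by their common fixed points, and there are none.

If the ideal for $H$ is zero, then the hull is finite and fixes a point of the Siegel space. By Lemma \ref{liouville}, $V$ is isotrivial, a contradiction. So this ideal is $\mathfrak{sp}(H)$. The ideal for $E$ maps onto $\mathfrak{sp}(H)$. Hence it contains $[\mathfrak{sp}(H),{\rm Hom}(H,R/V)]={\rm Hom}(H,R/V)$ and is everything.

Suppose that the ideal for $p\T^\sigma$ is zero. By Lemma \ref{liouville} the period map $J$ of $p\T^\sigma$ is constant along the leaves. The pullback of the Siegel metric by $J$ then gives leafwise flat semidefinite forms on $E\otimes(1,0)$ and $E\otimes(0,1)$. A nonzero such form is the covariance of a Gaussian measure on $E^*$, which projects to $\mathbb P(E^*)$. So both forms vanish. By (\ref{heis}) and its analog for the opposite horocycle flow, these two distributions generate the tangent bundle of $\mathcal X$ under brackets. Thus $J$ is constant, which contradicts the Zariski density in (F2).

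Now let $\kappa_\omega$ be a flat family for $\mu$. The measure $\int\kappa_\omega\,d\mu$ on the total space of $\mathbb P(\mathbb W)$ is invariant under the flat lifts of the vector fields in $V\otimes\R^2$. So are its translates under $\SL$. Average these translates as in (F1) and take a weak limit. As the fibres are compact, the limit projects to $\lambda$. It is invariant under the same vector fields, so its conditional measures are a flat family for $\lambda$. We have shown that this is impossible.
\end{proof}

Fix a small flow box of positive $\mu$-measure. Its space of plaques is a bounded open set $\Omega\subset\mathcal X$, with a transverse measure $\tau$ which we normalize to have mass one. The \emph{holonomy maps} between open subsets of $\Omega$ are restrictions of elements of $\Gamma$. They preserve $\tau$ and act ergodically. A measurable object over a set $A\subset\Omega$ is \emph{equivariant} if it is preserved almost everywhere by the holonomy between points of $A$.

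\begin{corollary}\label{irred}
Let $\tau(A)>0$.
\begin{enumerate}
\item For $\mathbb W$ as above, there is no equivariant family of probability measures on $\mathbb P(\mathbb W)$ over $A$.
\item In any bundle associated to $H$ or to $p\T^\sigma$, an equivariant subbundle over $A$ is almost everywhere invariant under $Sp(H_x)$ or $Sp(p\T^\sigma)$, respectively.
\item If $D\subset E$ is an equivariant subbundle over $\Omega$ with $pD\neq0$, then $D=E$.
\end{enumerate}
\end{corollary}

\begin{proof}
An equivariant family extends along the leaves to the saturation of $A$, which is conull. This gives (1). For (2), pass to an exterior power to obtain a line bundle. By (1) its projection to each nontrivial irreducible summand vanishes.

In (3) we have $pD=H$ by (2), and $D\cap(R/V)$ is constant by ergodicity. If it is a proper subspace, choose a nonzero functional on $R/V$ which vanishes on it. The unique extension which vanishes on $D$ is an equivariant section of $E^*$, contrary to (1).
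\end{proof}

\section{The transverse measure at small scales}\label{sec3}

We may assume that the planes $P(x)$, $x\in\Omega$, lie in a compact part of a chart $\R^m$ of the Grassmannian of planes in $p\T$. Let $\pi:\Omega\to\R^m$ be the resulting map. Its derivative induces isomorphisms $\iota_x:H_x\otimes\R^2\to\R^m$. A holonomy map $\gamma$ covers a local diffeomorphism $\bar\gamma$ of $\R^m$, and $D\bar\gamma\circ\iota_x=\iota_{\gamma x}\circ(\gamma\otimes1)$.

We will use the results of this section twice. Let $\zeta$ be either a constant map on $\Omega$ or the map $(a,b)\mapsto[pa]\in\mathbb P(p\T)$. Let $\tau_x$ be the conditional measure of $\tau$ on the level set of $\zeta$ through $x$, and let $\nu_x=\pi_*\tau_x$. Throughout this section we assume:
\begin{equation}\label{nonatomic}
\text{for almost every $x$, the measure $\nu_x$ has no atoms.}
\end{equation}

Our first lemma says that $\nu_x$ rarely looks like an atom. A related argument for $SL(2,\Z)$ acting on the torus appears in \cite{I10}. Put
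\[A(K,r)=\{x\mid\nu_x(B(\pi x,r/K))\geq(1-1/K)\,\nu_x(B(\pi x,Kr))\}.\]
These sets decrease as $K$ increases.

\begin{lemma}\label{nodirac}
$\lim_{K\to\infty}\limsup_{r\to0}\tau(A(K,r))=0$.
\end{lemma}

\begin{proof}
Otherwise there are $\eta>0$ and $r_j\to0$ such that $\tau(A(K,r_j))\geq\eta$ for every $K$ and all large $j$. Let $\kappa_{j,x}$ be the law of $[z-\pi x]\in\mathbb P(\R^m)$, where $z$ is distributed by the normalized restriction of $\nu_x$ to $B(\pi x,r_j)$. This is defined by (\ref{nonatomic}).

Let $O$ be a small relatively compact open subset of the domain of a holonomy map $\gamma$. For almost every $x\in O$, the map $\gamma$ takes $\tau_x|O$ to a multiple of $\tau_{\gamma x}|\gamma O$. By the Besicovitch differentiation theorem, the normalized restrictions of $\pi_*(\tau_x|O)$ and of $\nu_x$ to $B(\pi x,r)$ are asymptotic in total variation as $r\to0$. The same holds at $\gamma x$. Since $\bar\gamma$ is smooth, there is a constant $c>0$ with the following property. If $K$ is large, if $j$ is large depending on $x$ and $K$, and if $x\in A(K,r_j)$, then $\gamma x\in A(cK,r_j)$, and the bounded Lipschitz distance between $(D\bar\gamma)_*\kappa_{j,x}$ and $\kappa_{j,\gamma x}$ is $O(1/K)$. This also applies to $\gamma^{-1}$.

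Let $f_{j,L}$ be the average of the indicator functions of $A(2^l,r_j)$ over $L<l\leq2L$. Then $\limsup_j\int_O|f_{j,L}\circ\gamma-f_{j,L}|\,d\tau=O(1/L)$. Take a weak limit of the measures $\int f_{j,L}(x)\,\delta_x\otimes\kappa_{j,x}\,d\tau$, first in $j$ and then in $L$. The limit is holonomy invariant, has mass at least $\eta$, and projects to a measure bounded by $\tau$. It yields an equivariant family of probability measures on $\mathbb P(H\otimes\R^2)$. Sending $[w_1,w_2]$ to the line through its first nonzero entry gives such a family on $\mathbb P(H)$. This contradicts Corollary \ref{irred}.
\end{proof}

Let $X$ be a bounded random vector in $\R^m$ and let $Z$ be an independent standard Gaussian vector. We write $I(\,\cdot\,;\,\cdot\,)$ for mutual information.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item For a symmetric matrix $Q$ put $W=e^{(s+tQ)/2}X$ and $Y=W+Z$. Let $i(s,t)=I(X;Y)$ and let $\Cov$ be the conditional covariance matrix of $W$ given $Y$. Then $0\leq\EE\Cov\leq1$ and
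\[\partial_ti=\tfrac12\EE\tr(Q\Cov),\qquad
\partial_t^2i=\tfrac14\EE\|[Q,\Cov]\|^2+\tfrac12\partial_s\EE\tr(Q^2\Cov).\]
\item If $\psi-{\rm id}$ is $\epsilon$-Lipschitz with $\epsilon\leq1/2$, then $I(X;\psi(X)+Z)=I(X;X+Z)+O(\epsilon)$, with a constant depending only on $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\EE\Cov\leq\EE(W-Y)(W-Y)^T=1$. Diagonalize $Q$, with eigenvalues $\alpha_j$, and consider more generally $W_j=e^{s_j/2}X_j$. The standard derivative formulas for the Gaussian channel \cite{GSV05,PP09} read
\[\partial_{s_j}I(X;Y)=\tfrac12\EE\Cov_{jj},\qquad\partial_{s_k}\EE\Cov_{jj}=\delta_{jk}\EE\Cov_{jj}-\EE\Cov_{jk}^2.\]
For $s_j=s+t\alpha_j$ they give the formula for $\partial_ti$, and
\[\partial_t^2i-\tfrac12\partial_s\EE\tr(Q^2\Cov)=\tfrac12\sum_{j,k}(\alpha_j^2-\alpha_j\alpha_k)\EE\Cov_{jk}^2=\tfrac14\sum_{j,k}(\alpha_j-\alpha_k)^2\EE\Cov_{jk}^2.\]
This proves (1).

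If $\nu$ is the law of $X$, then
\[I(X;X+Z)=-\EE\log\int\exp\bigl((z-X)\cdot Z-\tfrac12|z-X|^2\bigr)d\nu(z).\]
Applying $\psi$ changes the exponent by $O(\epsilon(|z-X||Z|+|z-X|^2))$. By Jensen's inequality the information increases by at most $O(\epsilon)\EE(|X'-X||Z|+|X'-X|^2)$, where $X'$ is a conditionally independent copy of $X$ given $X+Z$. Since $X'-X$ is a difference of two standard Gaussian vectors, this is $O(\epsilon)$. The opposite inequality follows by using $\psi^{-1}$.
\end{proof}

Let $\mathcal P$ be the symmetric space of positive definite $m\times m$ matrices. Its geodesics are the curves $Be^{-tQ}B^T$. If $\tau(A)>0$, let $\tau_A$ be the normalized restriction of $\tau$ to $A$. For $x$ with law $\tau_A$ and $\Sigma\in\mathcal P$ define
\[I_A(\Sigma)=I\bigl(\pi x;\pi x+\Sigma^{1/2}Z\mid\zeta(x)\bigr),\qquad
\Phi_A^S(\Sigma)=\frac1S\int_0^S\bigl(I_A(e^{-s}\Sigma)-I_A(e^{-s}1)\bigr)ds.\]
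By Lemma \ref{calculus} the functions $\Phi_A^S$ are uniformly Lipschitz, and along a geodesic
\begin{equation}\label{hessian}
\frac{d^2}{dt^2}\Phi_A^S(Be^{-tQ}B^T)=\frac1{4S}\int_0^S\EE\|[Q,\Cov]\|^2ds+O(\|Q\|^2/S).
\end{equation}
Here $\Cov$ is the conditional covariance of $W=e^{(s+tQ)/2}B^{-1}\pi x$ given $W+Z$ and $\zeta(x)$. Let $\Phi_A$ be the limit of $\Phi_A^S$ along a fixed nonprincipal ultrafilter on the integers $S\geq1$. The convergence is locally uniform, and $\Phi_A$ is convex.

\begin{lemma}\label{convex}
There is a measurable family of uniformly Lipschitz convex functions $F_x$ on $\mathcal P$ such that $\Phi_A=\int F_x\,d\tau_A(x)$ for all $A$. Modulo constant functions, this family is equivariant.
\end{lemma}

\begin{proof}
Let $A=A_1\sqcup A_2$, and let $e\in\{1,2\}$ record the part containing $x$. By the chain rule,
\[I_A(\Sigma)-\sum_i\tau_A(A_i)I_{A_i}(\Sigma)=I(e;\pi x+\Sigma^{1/2}Z\mid\zeta(x)).\]
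The right hand side is bounded and decreasing in $\Sigma$, so it has a limit as $\Sigma\to0$. Hence it does not contribute to $\Phi_A$, and $A\mapsto\tau(A)\Phi_A(\Sigma)$ is additive. This set function is $O(\tau(A))$, so it has a density $F_x(\Sigma)$. The Lipschitz bound and midpoint convexity hold almost everywhere on a countable dense subset of $\mathcal P$ which is closed under midpoints. We extend $F_x$ by continuity.

Let $A$ be a small subset of the domain of a holonomy map $\gamma$, and let $D$ be the derivative of $\bar\gamma$ at a point of $\pi A$. Apply Lemma \ref{calculus}(2) to the conjugate of $D^{-1}\bar\gamma$ by $e^{s/2}\Sigma^{-1/2}$. We get
\[I_{\gamma A}(e^{-s}D\Sigma D^T)=I_A(e^{-s}\Sigma)+O({\rm diam}\,A),\]
uniformly in $s$. Thus $\Phi_{\gamma A}(D\Sigma D^T)-\Phi_{\gamma A}(DD^T)=\Phi_A(\Sigma)+O({\rm diam}\,A)$. As this holds for all small $A$, equivariance follows.
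\end{proof}

Choose a smooth symplectic trivialization $H_x=\R^{2n}$ near $\overline\Omega$. The matrices
\[\Sigma_x(B)=\iota_x(BB^T\otimes1)\iota_x^T,\qquad B\in Sp(2n,\R),\]
form a totally geodesic copy $\mathcal S_x\subset\mathcal P$ of the Siegel space of $H_x$. The family $\mathcal S_x$ is equivariant.

\begin{lemma}\label{constant}
For almost every $x$, the function $F_x$ is constant on a nonempty open subset of $\mathcal S_x$.
\end{lemma}

\begin{proof}
Suppose that $F_x|\mathcal S_x$ has no minimum on a set of positive measure. Let $\Sigma_{k,x}$ be the minimizer of $F_x+d(\cdot,\Sigma_x(1))^2/k$ on $\mathcal S_x$. It tends to infinity with $k$, since an accumulation point would minimize $F_x$. Such minimizers depend in a $1$-Lipschitz way on the base point \cite{J95}, so $d(\gamma\Sigma_{k,x},\Sigma_{k,\gamma x})$ is bounded in $k$. A weak limit of the Dirac masses at $\Sigma_{k,x}$ is therefore an equivariant family of probability measures on the visual boundary of $\mathcal S_x$. A boundary point determines a nonzero isotropic subspace of $H_x$, namely the smallest one preserved by its stabilizer. This in turn is a line in the primitive part of an exterior power of $H_x$. We have contradicted Corollary \ref{irred}.

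So the set of minima is nonempty and convex. It has nonempty interior in a unique complete totally geodesic submanifold of $\mathcal S_x$. The transvections along this submanifold generate an equivariant subalgebra of $\mathfrak{sp}(H_x)$, which is an ideal by Corollary \ref{irred}. If it were zero, the unique minimum would define an equivariant line in ${\rm Sym}^2H$. Hence the submanifold is $\mathcal S_x$.
\end{proof}

We can now show flatness at most scales. For later use we also require that the points we compare be close in the directions which $\pi$ forgets.

\begin{proposition}\label{flat}
Every set of positive measure in $\Omega$ contains a set $A$ of positive measure with the following property. There are numbers $S_j\to\infty$ and, for each $j$, a random triple $(x,x',s)$ and a $\sigma$-algebra $\mathcal G$ for which $x$ and $s$ are measurable, such that with $r=e^{-s/2}$:
\begin{enumerate}
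\item $s$ is uniform in $[0,S_j]$, and given $s$, each of $x,x'$ has law $\tau_A$.
\item $\zeta(x)=\zeta(x')$ and $|x-x'|\leq S_j^{-2}$.
\item The conditional law $\theta_j$ of $u=\iota_x^{-1}(\pi x'-\pi x)/r$ given $\mathcal G$ converges in distribution to a random Gaussian measure, whose support is $\R^{2n}\otimes U$ for a random subspace $0\neq U\subset\R^2$.
\end{enumerate}
If $\zeta$ is constant and $\pi_*\tau$ is absolutely continuous, then $U=\R^2$ almost surely.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of the observation.} By Lemma \ref{constant} we can choose $A$ and a relatively compact open set $\mathcal N\subset Sp(2n,\R)$ such that, for $x\in A$, the number $F_x(\Sigma_x(B))$ does not depend on $B\in\mathcal N$. Given $j$, divide $A$ into finitely many sets $A'$ of diameter at most $1/j$, and choose $x(A')\in A'$. There are arbitrarily large $S=S_j\geq j$ for which all functions $B\mapsto\Phi^S_{A'}(\Sigma_{x(A')}(B))$ vary by $O(1/j)$ on $\mathcal N$.

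Let $Q$ run through a basis of the symmetric matrices in $\mathfrak{sp}(2n,\R)$. Take a second difference of fixed small step along $t\mapsto Be^{-tQ/2}$, use (\ref{hessian}), and integrate over $B$ with respect to Haar measure. This shows that for some $B=B(A')\in\mathcal N$,
\begin{equation}\label{commute}
\sum_Q\frac1S\int_0^S\EE\|[Q\otimes1,\Cov]\|^2ds=O(1/j).
\end{equation}

Let $x$, $s$, $Z$ be independent, with $x$ and $s$ distributed as in (1). Let $A'$ be the set containing $x$, and put
\[W=r^{-1}(B^{-1}\otimes1)\,\iota_{x(A')}^{-1}\pi x,\qquad Y=W+Z.\]
Let $\mathcal G'$ be generated by $A',s,\zeta(x),Y$, and let $\theta_j'$ be the conditional law of $W-Y$ given $\mathcal G'$. Up to normalization, $\theta_j'$ is $e^{-|w|^2/2}$ times an affine image of $\pi_*(\tau_x|A')$. Its covariance is the matrix $\Cov$ in (\ref{commute}).

\emph{Step 2: limits are Gaussian.} The expectation of $\theta_j'$ is the standard Gaussian measure. So $\int e^{|w|^2/4}d\theta_j'$ has bounded expectation, and along a subsequence $\theta_j'$ converges in distribution to a random measure $\theta'$, together with all derivatives of its Laplace transform. Let $\Lambda(v)=\log\int e^{v\cdot w}d\theta'(w)$.

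The Hessian at $v$ of the corresponding function for $\theta'_j$ is the value of $\Cov$ for the observation $Y+v$. Given $A',s,\zeta(x)$, the law of $Y+v$ has relative entropy at most $|v|^2/2$ with respect to that of $Y$. Hence by (\ref{commute}) the commutators at $Y+v$ also tend to zero in probability. Thus almost surely the Hessian of $\Lambda$ commutes everywhere with all $Q\otimes1$. The matrices $Q$ generate the algebra ${\rm End}(\R^{2n})$, so
\[\partial_{(\alpha,i)}\partial_{(\beta,k)}\Lambda=\delta_{\alpha\beta}\,c_{ik}(v)\qquad(1\leq\alpha,\beta\leq2n,\ 1\leq i,k\leq2).\]
Given $\beta$, choose $\alpha\neq\beta$. Then $\partial_{(\beta,l)}c_{ik}=\partial_{(\alpha,k)}\partial_{(\beta,l)}\partial_{(\alpha,i)}\Lambda=0$. So $\Lambda$ is quadratic, and $\theta'$ is Gaussian with covariance $1\otimes c$. Let $U$ be the range of $c$.

\emph{Step 3: $U\neq0$.} Suppose that $\theta'$ is a Dirac mass with probability $\eta>0$. The conditional law of $-Z$ is $\theta'_j$. So for every $\epsilon>0$ and large $j$, with probability at least $\eta/2$ the vector $Z$ lies in a fixed ball and $\theta_j'(B(-Z,\epsilon))>1-\epsilon$. The Gaussian weight is bounded above and below on bounded sets. If $\epsilon$ is small in terms of $K$, the inequality defining $A(2K,r)$ therefore holds for $\pi_*(\tau_x|A')$ on this event. We were free to choose $S_j$ large after the sets $A'$. By Besicovitch differentiation we may thus assume that $x\in A(K,r)$ with probability at least $\eta/3$, for each $K$ and all large $j$. This contradicts Lemma \ref{nodirac}.

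Similarly, if $\zeta$ is constant and $\pi_*\tau$ is absolutely continuous, then Lebesgue differentiation shows that for $S_j$ large enough, $\theta'$ is the standard Gaussian measure.

\emph{Step 4: the second point.} Choose a partition of $A$ into $S^{O(1)}$ cells of diameter at most $S^{-2}$, and let $\xi$ be the cell of $x$. We claim that conditioning on $\xi$ in addition to $\mathcal G'$ does not change the limit $\theta'$.

Write $Y_s$ for the observation at scale $s$. Fix $L>0$, and realize $Y_s$ as $e^{-L/2}Y_{s+L}$ plus independent Gaussian noise. The function $f(s)=I(\xi;Y_s\mid A',\zeta(x))$ is increasing and $O(\log S)$, and
\[I(\xi;Y_{s+L}\mid A',\zeta(x),Y_s)=f(s+L)-f(s).\]
The average of this over $s\in[0,S]$ is $O(L\log S/S)$. By Pinsker's inequality, the conditional laws of $Y_{s+L}$ given $\mathcal G'$ and given $(\mathcal G',\xi)$ are asymptotic in total variation, in probability. Moreover $e^{-L/2}Y_{s+L}-W$ is Gaussian with covariance $e^{-L}$. Letting $j\to\infty$ and then $L\to\infty$ proves the claim.

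Let $x'$ be a conditionally independent copy of $x$ given $(\mathcal G',\xi)$, with corresponding vector $W'$. Let $\mathcal G$ be generated by $\mathcal G'$ and $x$. Then (1) and (2) hold, and
\[u=\iota_x^{-1}\iota_{x(A')}(B\otimes1)\bigl((W'-Y)+Z\bigr).\]
Pass to a subsequence along which $(B,Z,\theta_j')$ converges in distribution. In the limit, $-Z$ lies in the support of $\theta'$, and (3) follows.
\end{proof}

\section{Invariance under the horocycle flow}\label{sec4}

A \emph{piece} is a nonzero measure with compact support in $\Omega$ which has a smooth density on an affine space $z+L\otimes U$. Here $z\in\Omega$, $0\neq U\subset\R^2$, and $L\subset E_z$ is a subspace such that $pL$ is nonzero and isotropic. By isotropy, this affine space lies in $\mathcal X$ and is everywhere tangent to $E\otimes U$.

\begin{proposition}\label{pieces}
Under assumption (\ref{nonatomic}), some nonzero integral of pieces is bounded by a multiple of $\tau$. The map $\zeta$ is constant on the support of each of these pieces. If $\zeta$ is constant and $\pi_*\tau$ is absolutely continuous, then they all have $U=\R^2$.
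\end{proposition}

\begin{proof}
\emph{Step 1: an expanding Markov chain.} Choose holonomy maps $\gamma_1,\gamma_2,\dots$ and Lipschitz functions $f_i:\mathcal X\to[0,1]$ with compact support in their domains, such that every holonomy germ is the germ of some $\gamma_i$ at a point where $f_i>0$. Given $N$, put for $1\leq i\leq N$
\[\gamma_{-i}=\gamma_i^{-1},\qquad q_i=f_i/(2N+1),\qquad q_{-i}=q_i\circ\gamma_i^{-1},\]
and put $\gamma_0={\rm id}$ and $q_0=1-\sum_{i\neq0}q_i$. The Markov chain which moves from $x$ to $\gamma_ix$ with probability $q_i(x)$ preserves $\tau$. Write $x_k=\gamma^{(k)}x$ for its position at time $k$, where $\gamma^{(k)}=\gamma_{i_{k-1}}\cdots\gamma_{i_0}$.

Suppose that the top Lyapunov exponent on $H$ vanishes almost surely. The Markov case of Ledrappier's theorem \cite{L86} then gives probability measures $\kappa_x$ on $\mathbb P(H_x)$ with $\gamma_i\kappa_x=\kappa_{\gamma_ix}$ for almost every $x$ with $q_i(x)>0$. If this happened for every $N$, a weak limit would contradict Corollary \ref{irred}. So we can fix $N$ for which it does not. The exponent is an invariant function of a stationary Markov chain, so it depends only on the starting point. Apply Proposition \ref{flat} to a set of positive measure on which it exceeds some $2c>0$. Start the chain at $x$, conditionally independently of $\mathcal G$ and $x'$, and write $S=S_j$.

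\emph{Step 2: good times.} Let $|\gamma|$ be the norm of $\gamma$ on $p\T$. Fix $c_1>0$ such that $|\gamma^{(l)}|\leq e^{S/4}$ for $l\leq c_1S$. For a small $\delta>0$, call a time $1\leq l\leq c_1S$ \emph{good} if
\begin{enumerate}
\item[(i)] $|\gamma^{(k)}|\leq e^{-c(l-k)}|\gamma^{(l)}|$ for $0\leq k\leq l$,
\item[(ii)] $\sum_{k<l}(S^{-2}+\delta e^{-c(l-k)})/q_{i_k}(x_k)\leq\sqrt\delta$,
\item[(iii)] $\delta/2\leq r|\gamma^{(l)}|\leq\delta$.
\end{enumerate}
The sequence $\log|\gamma^{(l)}|-cl$ has bounded increments and grows at a rate greater than $c$. Its record times satisfy (i), and their lower density is bounded below by a positive constant. Since $\EE(1/q_{i_k}(x_k))\leq2N+1$, condition (ii) fails with probability $O(\sqrt\delta)$ for large $S$. So for small $\delta$, the expected number of times satisfying (i) and (ii) is at least a fixed multiple of $S$.

Condition (iii) says that $s$, which is independent of the chain, lies in an interval of length $2\log2$ in $[0,S]$. Hence the expected number of good times is bounded below. By (i) and (iii), the number of good times is always bounded above.

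\emph{Step 3: distortion.} Let $l$ be good and $|u|<1$. We can write $x'=g(x+w)$ with $g\in GL(2,\R)$ and $w\in E_x\otimes\R^2$, where
\[|g-1|+|w|=O(S^{-2}),\qquad pw=r(u+o(1)).\]
Each $\gamma_i-1$ vanishes on $R/V$ and hence factors through $p$. Telescoping and (i) give, for $v\in\T/V$ and $k\leq l$,
\begin{equation}\label{tele}
|\gamma^{(k)}v-v|=O\Bigl(\sum_{k'<k}|\gamma^{(k')}||pv|\Bigr)=O\bigl(e^{-c(l-k)}|\gamma^{(l)}||pv|\bigr).
\end{equation}
As $\gamma^{(k)}x'=g(x_k+\gamma^{(k)}w)$, we get $|\gamma^{(k)}x'-x_k|=O(S^{-2}+\delta e^{-c(l-k)})$.

Let $q_{\mathbf i}(y)$ be the probability that the chain starting at $y$ follows the word $\mathbf i=(i_0,\dots,i_{l-1})$. The functions $q_i$ are Lipschitz, so (ii) gives $q_{\mathbf i}(x')\geq(1-O(\sqrt\delta))q_{\mathbf i}(x)\geq q_{\mathbf i}(x)/2$ for small $\delta$.

Let $0\leq\chi\leq1$ be smooth, supported in the open unit ball, and positive at $0$. Define
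\[\rho_j=\EE\sum_{l\text{ good}}\chi(u)\,\delta_{\gamma^{(l)}x'}.\]
Condition (iii) involves only the word and $s$, and $x'$ has law $\tau_A$ given $s$. So for $\varphi\geq0$, stationarity of $\tau$ gives
\[\rho_j(\varphi)\leq\sum_{l\leq c_1S}\ \sum_{|\mathbf i|=l}\frac{2\log2}{S}\int2q_{\mathbf i}(y)\varphi(\gamma_{\mathbf i}y)\,d\tau_A(y)\leq\frac{4c_1\log2}{\tau(A)}\,\tau(\varphi).\]

\emph{Step 4: the limit.} At a good time, $x_l$ lies in the compact union of the supports of the $q_i$, $i\neq0$. So does $\gamma^{(l)}x'$ if $|u|<1$. By (\ref{tele}), the maps $r(\gamma^{(l)}-1)$ induce bounded linear maps $M_l:H_x\to\T/V$, and
\[\gamma^{(l)}x'=x_l+(M_l\otimes1)u+o(1)\qquad(|u|<1).\]
Pass to a weak limit of the measures $\EE\sum_{l\text{ good}}\delta_{(x_l,M_l,\theta_j)}$. By Step 2 the limit is nonzero, and for almost every triple $(z,M,\theta)$ the measure $\theta$ is as in Proposition \ref{flat}(3).

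Since $r\to0$ in probability, $M$ takes values in $E_z$. Its image is isotropic because $\gamma^{(l)}$ is symplectic. We have $pM\neq0$ by (iii), because $\gamma^{(l)}$ is bounded on $P(x)$. Thus the image of $\chi\theta$ under $u\mapsto z+(M\otimes1)u$ is a piece, and $\rho_j$ converges to the integral of these pieces. Finally, the identity $\zeta(\gamma^{(l)}x')=\zeta(x_l)$ passes to the limit.
\end{proof}

Call a vector field $X\in L^1(\vartheta)$ \emph{admissible} for a finite measure $\vartheta$ if it has compact support and there is $h\in L^1(\vartheta)$ with
\[\int X\varphi\,d\vartheta=\int h\varphi\,d\vartheta\quad\text{for all smooth }\varphi.\]
Admissible fields are preserved by multiplication with smooth functions.

\begin{lemma}\label{dpr}
Let $f$ be a smooth map to $\R^d$. If $X_1,X_2,\dots$ are admissible for $\vartheta$ and the vectors $df(X_i)$ span $\R^d$ almost everywhere, then $f_*\vartheta$ is absolutely continuous.
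\end{lemma}

\begin{proof}
For smooth $\chi$, the conditional expectation of $\chi\,df(X_i)$ given $f$ is admissible for $f_*\vartheta$. As $\chi$ runs through a countable dense set, these fields span $\R^d$ almost everywhere, since a covector annihilating all of them at a point annihilates all $df(X_i)$ almost everywhere on its fibre. Now apply Corollary 1.12 of \cite{DR16}. It states that a measure on $\R^d$ is absolutely continuous if it is absolutely continuous with respect to each of $d$ vector measures whose divergences are measures and whose directions are independent almost everywhere.
\end{proof}

For $U\subset\R^2$ let $D_U\subset E\otimes U$ be the smallest measurable subbundle containing all fields in $E\otimes U$ which are admissible for $\tau$ on $\Omega$. It is spanned by countably many of them. It is equivariant, because an admissible field can be cut off and pushed forward by a holonomy map.

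\begin{lemma}\label{line}
\begin{enumerate}
\item If $\pi_*\tau$ has no atoms, then $D_\ell=E\otimes\ell$ for some line $\ell\subset\R^2$.
\item If (\ref{nonatomic}) holds for $\zeta=[pa]$, then $D_\ell=E\otimes\ell$ for $\ell=\R(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each piece in Proposition \ref{pieces}, choose measurably $v\in L$ with $pv\neq0$ and $0\neq e\in U$. Restrict to a set of pieces of positive measure on which $v\otimes e$ is nearly constant and the derivatives of the densities are bounded. Multiply each piece by $v\otimes e$ and integrate. The result is $X\tau$ for an admissible field $X$, because the derivative of a smooth nonnegative density vanishes where the density does. The field $X$ is nonzero on a set of positive measure and takes values in a narrow cone.

If almost all $U$ contain a fixed line $\ell$, we take $e\in\ell$ and obtain $pD_\ell\neq0$. Then $D_\ell=E\otimes\ell$ by Corollary \ref{irred}(3). This proves (2), since $[pa]$ is constant on a piece only if $U=\R(0,1)$.

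For (1), take $\zeta$ constant. By Corollary \ref{irred}(2) and ergodicity, $pD_{\R^2}=H\otimes U_0$ for a constant subspace $U_0$. Almost all $U$ lie in $U_0$, as otherwise the construction above with $e\notin U_0$ gives a contradiction. If $U_0$ is a line we are done. If $U_0=\R^2$, then $\pi_*\tau$ is absolutely continuous by Lemma \ref{dpr}, so almost all $U$ equal $\R^2$.
\end{proof}

The next lemma uses the bracket relation (\ref{heis}). It is close to results for Carnot groups in \cite{DMMPR22}, and its compactness argument is adapted from \cite{DR16}.

\begin{lemma}\label{bracket}
Let $\langle\,,\rangle$ be a nonzero skew form on $\R^d$ and let $\vartheta$ be a finite measure on $\R^d\times\R$. Suppose that there are admissible fields $\nabla_{X_1},\nabla_{X_2},\dots$, in the notation of (\ref{heis}), such that the $X_k$ span $\R^d$ almost everywhere. Then $\vartheta=\int\vartheta_y\,dy$ for measures $\vartheta_y$ without atoms on the lines $\{y\}\times\R$.
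\end{lemma}

\begin{proof}
The projection of $\vartheta$ to $\R^d$ is absolutely continuous by Lemma \ref{dpr}, so the disintegration exists. Suppose that $\vartheta_y$ has an atom at $t(y)$, of mass $\alpha(y)$, for $y$ in a set of positive measure. We may assume that $X_1,\dots,X_d$ form a basis at these atoms. Let $h_k$ be the function associated with $\nabla_{X_k}$.

Choose a density point $y_0$ of this set at which $t(y)$ and $\alpha(y)$ are approximately continuous. We also require that $y_0$ be a Lebesgue point of
\[\int\chi\,d\vartheta_y,\qquad\int\chi|X_k-v|\,d\vartheta_y,\qquad\int(|h_k|+|X_k|)\,d\vartheta_y\]
for rational $v$ and for a countable family of smooth cutoff functions $\chi(t)$ adapted to rational intervals. Put $\alpha=\alpha(y_0)$ and $v_k=X_k(y_0,t(y_0))$. For $\eta$ in the unit ball and $y=y_0+r\eta$ define
\[f(\eta)=\int\chi(t)e^{i(t+\langle y_0,y\rangle)/r^2}d\vartheta_y(t),\qquad G_k(\eta)=\int\chi(t)e^{i(t+\langle y_0,y\rangle)/r^2}X_k\,d\vartheta_y(t).\]
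Take a sequence of cutoffs $0\leq\chi\leq1$ which equal $1$ near $t(y_0)$ and whose supports shrink to this point, and let $r\to0$ sufficiently fast. Then in $L^1$ of the unit ball,
\[|f|\to\alpha,\qquad G_k-fv_k\to0,\qquad\dv G_k+i\langle\eta,G_k\rangle\to0.\]
The first two limits follow from the choice of $y_0$. For the third, test admissibility with $\varphi(\eta)\chi(t)e^{i(t+\langle y_0,y\rangle)/r^2}$ and use $\nabla_v(t+\langle y_0,y\rangle)=-r\langle\eta,v\rangle$. The terms containing $h_k$ and $\chi'$ acquire a factor $r$.

Let $\psi$ be smooth with compact support in the ball. Since the $v_k$ form a basis, the gradient of $\psi f$ has the form $\dv G+g$, where the matrix field $G$ tends to $0$ in $L^1$ and $g$ is bounded in $L^1$. Hence
\[\psi f=(1-\Delta)^{-1}(\psi f-\dv g)-(1-\Delta)^{-1}\dv\dv G.\]
The first term is precompact in $L^1$. The second tends to $0$ in measure by the weak $(1,1)$ inequality of Calder\'on and Zygmund. As $|f|\to\alpha$ in $L^1$, the functions $f$ are uniformly integrable. So a subsequence converges locally in $L^1$ to a function $f_\infty$ with
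\[|f_\infty|=\alpha,\qquad\partial_vf_\infty=-i\langle\eta,v\rangle f_\infty\quad\text{for all }v.\]
Equality of mixed derivatives gives $\langle v,w\rangle f_\infty=0$ for all $v,w$, a contradiction.
\end{proof}

\begin{proposition}\label{horo}
If $D_\ell=E\otimes\ell$ for $\ell=\R(1,0)$, then $\mu$ is invariant under the horocycle flow $u_t$, and the conditional measures of $\tau$ on the level sets of $b$ are absolutely continuous. The analogous statement holds for $\ell=\R(0,1)$ and the opposite horocycle flow.
\end{proposition}

\begin{proof}
The fields spanning $D_\ell$ annihilate functions of $b$. Multiplying test functions by such functions shows that these fields are admissible for almost every conditional measure on a level set of $b$. So Lemma \ref{bracket} applies in the coordinates of (\ref{heis}). In particular, the conditional measures of $\tau$ on horocycles have no atoms.

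Choose a smaller flow box of positive measure, with space of plaques $\Omega'$, and $\epsilon>0$ such that $u_t$ maps it into the original flow box for $|t|\leq\epsilon$. For $x\in\Omega'$, the conditional measure on the horocycle $t\mapsto u_tx$ defines a probability measure $\beta_x$ on $[-\epsilon,\epsilon]$. Suppose that a path in a leaf joins $x,y\in\Omega'$ with holonomy $\gamma$. Its images under $u_t$ are paths in leaves with the same monodromy. Thus $\gamma$ preserves $\tau$ near the whole segment $u_{[-\epsilon,\epsilon]}x$, and $\beta_x=\beta_y$ almost surely. By ergodicity, $\beta_x$ is almost everywhere equal to a fixed measure $\beta$.

By the ergodic decomposition theorem \cite{V63}, there is a Borel set $G\subset\Omega$ with $\tau(G)=1$ which is null for every other ergodic invariant probability measure on $\Omega$. For almost every $x\in\Omega'$ we have $u_tx\in G$ for $\beta$-almost every $t$. By Fubini's theorem, for $\beta$-almost every $t$ the transverse measure of the ergodic invariant measure $(u_t)_*\mu$ gives positive mass to $G$. For these $t$ we have $(u_t)_*\mu=\mu$. Since $\beta$ has no atoms, the closed group of all $t$ with $(u_t)_*\mu=\mu$ is uncountable, hence equal to $\R$.

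The measures $\vartheta_y$ of Lemma \ref{bracket} are therefore absolutely continuous, and so are the conditional measures on the level sets of $b$.
\end{proof}

\section{Invariant measures on affine invariant manifolds}\label{sec5}

It remains to deal with atoms.

\begin{lemma}\label{atoms}
Let $\cC,V,\mu$ be as in Theorem \ref{general}. Then $\pi_*\tau$ has no atoms. If the law of $[pb]$ has an atom, then $\cC$ is defined over $\Q$ and the atom is a rational line.
\end{lemma}

\begin{proof}
Suppose that $P(x)$, or the line through $pb$, equals a fixed subspace $\Lambda$ on a set $A$ of positive measure. The holonomy between points of $A$ preserves $\Lambda$ and acts on cohomology by integral matrices. So it preserves $\Lambda^\sigma=\sigma(\Lambda\otimes\C)$ for every field automorphism $\sigma$ of $\C$.

If $\sigma$ is nontrivial on the field of definition of $\cC$, then $\Lambda^\sigma$ is a proper nonzero equivariant complex subbundle of $p\T^\sigma\otimes\C$. This contradicts Corollary \ref{irred}(2). So $\cC$ is defined over $\Q$. By the same corollary, $\Lambda^\sigma\subset(P(x)\oplus H_x)\otimes\C$ is invariant under $Sp(H_x)$ for almost every $x\in A$.

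If $\Lambda$ is a plane, each $\Lambda^\sigma$ is therefore the complexification of $\Lambda$ or of $\Lambda^\perp$. So the involution which is $1$ on $\Lambda$ and $-1$ on $\Lambda^\perp$ is a multiple of a rational endomorphism, and its $\Gamma$-orbit is closed and discrete. The differentials with $P\in\Gamma\Lambda$ then form a closed $\SL$-invariant subset of $\cC$. It is proper because the rank is at least two, and it has positive $\mu$-measure. This contradicts the density of almost all orbits, so $\pi_*\tau$ has no atoms.

If $\Lambda$ is a line, then $\Lambda^\sigma\subset P(x)\otimes\C$ for almost every $x\in A$. Two of these planes are distinct, and they meet in $\Lambda$. Thus $\Lambda^\sigma=\Lambda\otimes\C$ for all $\sigma$, and $\Lambda$ is rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
By Lemmas \ref{atoms} and \ref{line}, $D_\ell=E\otimes\ell$ for some line $\ell$. After rotating $\mu$ we may assume that $\ell=\R(1,0)$. By Proposition \ref{horo}, $\mu$ is invariant under the horocycle flow, and the conditional law of $a$ given $b$ is absolutely continuous on the hyperplane $\langle a,b\rangle=1$. This is the assertion about strong unstable leaves. Let $\eta$ be the law of $[pb]$.

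If $\eta$ has an atom, then by Lemma \ref{atoms} the manifold $\cC$ is defined over $\Q$, and on a set of positive measure the imaginary parts of the absolute periods form a cyclic group. This group is constant along leaves, hence constant almost everywhere. After applying a diagonal matrix it is $\Z$.

Suppose that $\eta$ has no atoms. The hyperplane $\langle\cdot,b\rangle=1$ is an affine chart of $\mathbb P(p\T)$, so the law of $([pa],[pb])$ is absolutely continuous with respect to ${\rm Leb}\times\eta$. For $\eta\times\eta$-almost every pair, the two points are distinct. The points collinear with them form a Lebesgue null set, because $\dim p\T\geq4$. By Fubini's theorem, the projection of $\eta$ from almost every point $[pa]$ has no atoms. Thus (\ref{nonatomic}) holds for $\zeta=[pa]$.

By Lemma \ref{line}(2) and Proposition \ref{horo}, $\mu$ is also invariant under the opposite horocycle flow, and hence under $\SL$. Now (F1) gives $\mu=\lambda$.
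\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Suppose that the Hodge structure is constant along a leaf. By Torelli's theorem the Riemann surface is constant along it. So is the differential, which is determined by its absolute periods. Hence no $V\neq0$ is isotrivial.

Almost every ergodic component of a measure as in the theorem satisfies the same two hypotheses. Differentials in translates of $\mathcal Q_\Z$ do not have dense periods. By Theorem \ref{general}, almost every component is thus the Lebesgue measure. The Lebesgue measure is itself invariant and satisfies the hypotheses.
\end{proof}

For Theorem \ref{classify} we need the isotrivial case. In rank one, compare the dichotomy in \cite{Y21}.

\begin{lemma}\label{iso}
Let $V=R$. If $\cC$ has rank one, then either all leaves are closed or $\lambda$ is the only invariant probability measure. If $\cC$ has rank at least two and $R$ is isotrivial, then all leaves are closed.
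\end{lemma}

\begin{proof}
In rank one, $\SL$ acts simply transitively on $\mathcal X$. The connected cover of $\cC$ which trivializes $p\T$ maps equivariantly to $\mathcal X$, so it is the product of $\mathcal X$ with a leaf. An invariant measure thus corresponds to a $\Gamma$-invariant Radon measure on $\mathcal X$. By (F2) the image of $\Gamma$ in $Sp(p\T)\cong\SL$ is discrete or dense. In the first case all leaves are closed. In the second case the Radon measure is a Haar measure.

Now let $R$ be isotrivial and the rank at least two. The period map $J$ of $p\T$ is locally a real analytic function on $\mathcal X$, and $J\circ\gamma=\gamma J$ for every holonomy map. Suppose that a leaf meets a transversal in distinct points $x_i=\gamma_ix$ which converge to a point $x_\infty$ of the transversal. The symplectic group acts properly on the Siegel space, so we may assume that the $\gamma_i$ converge in $Sp(p\T)$. The elements $\delta_i=\gamma_{i+1}\gamma_i^{-1}\neq1$ tend to $1$. They satisfy $J\circ\delta_i=\delta_iJ$ near $x_i$, and by analyticity on a fixed ball about $x_\infty$.

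A limit $Q\neq0$ of the normalized logarithms of the $\delta_i$ satisfies $dJ(Qx)=Q\cdot J(x)$ on this ball, and hence on the universal cover of $\cC$. The solutions $Q$ of this equation form a $\Gamma$-invariant subspace of $\mathfrak{sp}(p\T)$, which is everything by (F2). So $\mathfrak{sp}(H_x)$, which annihilates $x$, fixes $J(x)$. This is impossible, since stabilizers in the Siegel space are compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classify}]
Lift $\mu$ to an ergodic measure on a cover with numbered zeros, and let $V$ be the subspace defining the foliation. Let $\cC$ be an affine invariant submanifold of smallest dimension with $\mu(\cC)>0$. It meets some plaque in a set of positive volume, so $V$ is tangent to a local branch of $\cC$. Since the monodromy fixes $V$, it is tangent to $\cC$ everywhere. Hence $\cC$ is saturated, $\mu(\cC)=1$, and $V$ is the space $R$ of $\cC$. By (F1) and minimality, almost every orbit is dense in $\cC$.

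If $\cC$ has rank one or $R$ is isotrivial, then by Lemma \ref{iso} either $\mu=\lambda$ or all leaves are closed. In the latter case each leaf meets a compact transversal in a finite set, so the ergodic measure $\mu$ is carried by one leaf.

Otherwise Theorem \ref{general} applies. If $\mu\neq\lambda$, then $\cC$ is defined over $\Q$ and a translate of $\mu$ is carried by $\cC_\Z$. Since $V=R$, its transverse measure is carried by countably many level sets of $b$, and it is absolutely continuous on each. So this translate has a density with respect to the Lebesgue measure of $\cC_\Z$. The density is constant along leaves, and by ergodicity it takes only one nonzero value.
\end{proof}

\end{document}
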